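# The cover time of a closed surface: limit law and the last uncovered points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every closed Riemannian surface the normalized Brownian $\varepsilon$-cover time converges in law to a randomly shifted Gumbel variable. The shift is a universal constant plus the logarithm of the total mass of a critical Liouville measure. More generally, the whole field of late hitting times converges, jointly with the occupation field, to a Poisson process directed by that measure. A limit law for the Brownian cover time was previously known only on the flat torus.

## 1. Introduction

Let $(M,g)$ be a smooth, compact, connected surface without boundary, with distance $d$, area measure $v$ and total area $A$. Let $X$ be Brownian motion on $M$, with generator $\frac12\Delta$, started at $x_0$. Put
$$\mathcal T_\varepsilon(x)=\inf\{t:d(X_t,x)<\varepsilon\},\qquad C_\varepsilon=\max_{x\in M}\mathcal T_\varepsilon(x),$$
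$$L=\log\tfrac1\varepsilon,\qquad m_\varepsilon=2L-\tfrac12\log L,\qquad t_\varepsilon(a)=\tfrac A{2\pi}(m_\varepsilon+a)^2 .$$
Using closed balls would not change the limit laws of $C_\varepsilon$, as one sees by comparing the radii $\varepsilon$ and $\varepsilon(1\pm\varepsilon)$.

### 1.1 Previous results

Dembo, Peres, Rosen and Zeitouni [DPRZ] proved that $C_\varepsilon\sim\frac{2A}\pi L^2$ on every $M$. On the flat torus, Belius and Kistler [BK] found the second term,
$$C_\varepsilon=\tfrac A\pi L\big(2L-(1+o(1))\log L\big).$$
They asked for the limit law, and predicted that the regions missed longest form a Poisson cluster process of random intensity. The two strongest later results for Brownian motion are the following.

**Belius, Rosen and Zeitouni [BRZ].** On the unit sphere,
$$\sqrt{2\pi C_\varepsilon/A}-m_\varepsilon\quad\text{is tight as }\varepsilon\to0.\tag{1}$$

**Dembo, Rosen and Zeitouni [DRZ, Theorem 1.1].** On the flat unit torus $\mathbb T^2$ there is a random variable $X_\star\in(0,\infty)$ such that, for every $a\in\mathbb R$,
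$$P\big(\sqrt{2\pi C_\varepsilon}\le m_\varepsilon+a\big)\to E\exp(-X_\star e^{-2a}).\tag{2}$$

Convergence on the sphere was conjectured in [BRZ]. The proof of (2) uses a tiling of the torus, and its authors state that they do not know how to carry out that step on other surfaces, not even the sphere. To my knowledge, only the leading order was known on a general surface.

For lattice walks, Louidor and Saglietti [LS] obtained the joint limit of the cover time and the last visited vertex in wired planar domains. Zhou [Zh] gives the limit law of the cover time of the discrete torus. Both limits are expressed through critical Gaussian multiplicative chaos.

### 1.2 New results

Define the *lateness field* and the *occupation field* by
$$\xi_\varepsilon(x)=\sqrt{2\pi\mathcal T_\varepsilon(x)/A}-m_\varepsilon,\qquad \langle h_\varepsilon,f\rangle=\frac\pi{m_\varepsilon}\int_0^{t_\varepsilon(0)}\Big(f(X_t)-\frac1A\int f\,dv\Big)dt .$$
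We view $h_\varepsilon$ in the Sobolev space $H^{-3}(M)$. We view $\xi_\varepsilon$ in the space $\mathcal S$ of upper semicontinuous functions $M\to[-\infty,\infty]$, with the Hausdorff topology on hypographs. This space is compact. The map $\xi\mapsto\sup_V\xi$ is lower semicontinuous for open $V$ and upper semicontinuous for closed $V$.

Let $h$ be the zero-mean Gaussian free field (GFF) on $M$, with covariance $2\pi(-\Delta)^{-1}$. Let $\mu$ be the critical Liouville measure of $-h$. In isothermal coordinates with $g=e^{2\sigma}|dx|^2$, and with $h_r(x)$ the average of $h$ over the circle of radius $r$ about $x$,
$$\mu(dx)=e^{4\sigma(x)}\lim_{r\to0}\big(h_r(x)+2\log\tfrac1r\big)\,r^2e^{-2h_r(x)}\,dx .\tag{3}$$
The limit exists in probability, in the vague topology [Po, Theorem 1.1]. It does not depend on the coordinates [DRSV2, Theorem 13]. Almost surely, $\mu$ is finite, has no atoms, and charges every nonempty open set [DRSV1, DRSV2]. These results are stated for the Dirichlet GFF. They apply here because $h$ is locally such a field plus a continuous function.

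**Theorem 1.** *There is a universal constant $\kappa\in(0,\infty)$ such that, for every $(M,g)$ and every $x_0$,*
$$(h_\varepsilon,\xi_\varepsilon)\Longrightarrow(h,\xi)\quad\text{in }H^{-3}(M)\times\mathcal S\qquad(\varepsilon\to0).$$
*Here, given $h$, the points $(x_i,a_i)$ form a Poisson process on $M\times\mathbb R$ of intensity $\kappa\,\mu(dx)\,2e^{-2a}da$. We set $\xi(x_i)=a_i$, and $\xi=-\infty$ elsewhere.*

**Corollary 2.** *Fix $z\in\mathbb R$ and let $\mathcal U_\varepsilon=\{x:\mathcal T_\varepsilon(x)>\frac A\pi L(2L-\log L+z)\}$.*

*(a) We have*
$$P\Big(\frac{C_\varepsilon}{(A/\pi)L}\le 2L-\log L+z\Big)\longrightarrow E\exp\big(-\kappa\,\mu(M)e^{-z}\big).$$
*The final position $X_{C_\varepsilon}$ converges in law, jointly with $h_\varepsilon$ and the normalized cover time. Given $h$, its limit has law $\mu/\mu(M)$ and is independent of the limit of the cover time.*

*(b) Jointly with $h_\varepsilon$, the closure of $\mathcal U_\varepsilon$ converges in law, in the Hausdorff topology, to a Poisson process of intensity $\kappa e^{-z}\mu$.*

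*(c) For every $\eta\in(0,1)$,*
$$\lim_{\theta\to0}\limsup_{\varepsilon\to0}P\big(\exists\,x,y\in\mathcal U_\varepsilon:\ \varepsilon^{1-\eta}\le d(x,y)\le\theta\big)=0 .$$

Part (a) gives the limit law on all closed surfaces, and in particular proves the conjecture for the sphere. The results also go beyond (2) on the torus. They identify $X_\star$ in law with $\kappa\mu(\mathbb T^2)$, give the law of the last point covered, and show that the uncovered set is a Poisson collection of clusters of diameter at most $\varepsilon^{1-o(1)}$.

The only cover-time results we use are (1) and (2). The preprint result (2) enters once, to show that $\kappa$ does not depend on a subsequence. From (1) alone we obtain tightness on every surface, and the form of every subsequential limit. We do not compute $\kappa$.

### 1.3 Method

We compare the covering of small, well separated squares with independent copies of one planar experiment that does not depend on $M$. We never compute the tail of that experiment. Instead, a Gaussian law of large numbers shows that the tail matters only through a single number $\kappa$. This yields an upper bound on the mean number of late points, and a stochastic lower bound by a Poisson variable with the same mean. The two bounds force equality.

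Several ingredients have known sources.

- The comparison uses the soft local times of Popov and Teixeira [PT]; see also [CGPV, BGP].
- Thinning the set left uncovered at a slightly earlier time is used in [Be, CLS, LS, Zh].
- Section 3 adapts the Bessel change of measure and the truncated second moment of [AS, Ber, Po].
- Identifying a limit with critical chaos up to a constant is in the spirit of [BL].

## 2. Conventions

**Martingales.** For a bounded measurable vector field $V$, the Itô integral $\int V\cdot dX$ is a martingale with bracket $\int|V|^2dt$. If $f$ is smooth with mean zero and $-\Delta U=2\pi f$, then
$$\pi\int_0^tf(X_s)\,ds=\int_0^t\nabla U\cdot dX+U(x_0)-U(X_t).\tag{4}$$
By the ergodic theorem and the martingale central limit theorem, finitely many variables $m_\varepsilon^{-1}\int_0^{t_\varepsilon(0)}V\cdot dX$ converge jointly to centered Gaussians with covariances $\frac1{2\pi}\int V\cdot V'dv$. By Doob's inequality, they change by $o_P(1)$ if $t_\varepsilon(0)$ is replaced by a random time whose ratio to $t_\varepsilon(0)$ tends to $1$ in probability.

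Elliptic regularity and (4) give $E\langle h_\varepsilon,f\rangle^2\le C\|f\|_{H^1}^2$. By Weyl's law, $E\|h_\varepsilon\|^2_{H^{-5/2}}$ is therefore bounded, so $h_\varepsilon\Rightarrow h$ in $H^{-3}$. In the same way, replacing $t_\varepsilon(0)$ by $t_\varepsilon(b)$, for fixed $b$, changes $h_\varepsilon$ by $o_P(1)$ in $H^{-3}$.

Thus the pairs $(h_\varepsilon,\xi_\varepsilon)$ are tight. A *limit point* is any subsequential limit in law $(h,\xi)$.

**Charts.** A *chart* consists of a round isothermal coordinate disc $D$, whose coordinates extend to a neighbourhood of $\overline D$, and a smooth $\chi\ge0$ supported off $\overline D$ with $\int\chi\,dv=1$. By rescaling coordinates, for every $\eta>0$ each point of $M$ lies in arbitrarily small charts with $0\le\sigma\le\eta$, and in others with $-\eta\le\sigma\le0$. Discs and squares in a chart are Euclidean.

Given a chart and a limit point, set
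$$h_\chi=\langle h,\chi\rangle,\quad \hat h=h-h_\chi,\quad \hat\xi=\xi+h_\chi,\quad \hat\mu=e^{2h_\chi-4\sigma}\mu,\quad Z_t(x)=\hat h_{e^{-t}}(x)+2t .$$
We use a jointly continuous version of $Z$.

For a finite union $B\subset D$ of disjoint closed discs, let $\mathcal F_B$ be the completed $\sigma$-field generated by the $\langle\hat h,f\rangle$ with $f$ smooth and supported off $B$. The averages of $\hat h$ on the boundary circles of $B$ are $\mathcal F_B$-measurable. Write $\mathcal F_{x,s}$ when $B=\overline B(x,e^{-s})$. By the Markov property of the GFF, $(Z_t(x)-Z_s(x))_{t\ge s}$ is a Brownian motion with drift $2$, independent of $\mathcal F_{x,s}$.

## 3. A Gaussian law of large numbers

Fix a chart and a nonnegative $\phi\in C_c(D)$ with support $K$. Fix an integer $t_0\ge1$ with $2e^{-t_0}<\operatorname{dist}(K,\partial D)$. For $\beta\ge1$ define
$$I_t(x)=1\{Z_s(x)>-\beta\text{ for }t_0\le s\le t\},\qquad \Omega_\beta=\{Z>-\beta\text{ on }K\times[t_0,\infty)\}.$$

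The weight $e^{2k-2Z_k(x)}$ has bounded mean. Under the normalized weighted law, $Z(x)$ is a driftless Brownian motion on $[t_0,k]$, whose starting value is Gaussian with bounded mean and variance.

Let $R$ be a three-dimensional Bessel process, started at $y$ under $\mathbf E_y$. For $\beta\ge0$, $z>-\beta$ and any functional $\Psi\ge0$ of the path on $[s,k]$, Girsanov's theorem and the Doob transform give
$$E\big[e^{2k-2Z_k}\Psi(Z);\,Z>-\beta\text{ on }[s,k]\,\big|\,Z_s=z\big]=e^{2s-2z}(z+\beta)\,\mathbf E_{z+\beta}\frac{\Psi(R_{\cdot-s}-\beta)}{R_{k-s}}.\tag{5}$$
We also use the bound $\mathbf E_yR_t^{-2}\le1/t$.

The next fact is standard; we include a short proof.

**Lemma 3.** *$P(\Omega_\beta)\to1$ as $\beta\to\infty$.*

*Proof.* For an integer $k>t_0$, let $E_k$ be the event that $Z>-\beta$ on $K\times[t_0,k]$ but not on $K\times[k,k+1]$. Cover $K$ by $Ce^{2k}$ discs of radius $e^{-k}$ with centres $x\in K$. Let $O_x$ be the oscillation of $Z$ on $(K\cap B(x,e^{-k}))\times[k,k+1]$. On $E_k$, some centre satisfies $I_k(x)=1$ and $Z_k(x)+\beta\le O_x$.

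Let $\tilde P$ be the weighted law at $x$. For $l\ge1$, the reflection principle gives
$$\tilde P\big(I_k(x)=1,\ Z_k(x)+\beta\le l\big)\le C\beta l^2k^{-3/2}.$$
On the set defining $O_x$, increments of $Z$ have variance at most $C(e^k|y-y'|+|t-t'|)$; see the proof of [HMP, Proposition 2.1]. The weighting shifts $Z$ there by $-2k+O(1)$. Hence the inequalities of Dudley and Borell give $\tilde P(O_x\ge l-1)\le Ce^{-cl^2}$.

Splitting according to $l=\lceil Z_k(x)+\beta\rceil$, we obtain
$$P(E_k)\le C\sum_{l\ge1}e^{2l-2\beta}(\beta l^2k^{-3/2})^{3/4}e^{-cl^2/4}\le C\beta e^{-2\beta}k^{-9/8}.$$
Sum over $k$, and use continuity of $Z$ on $K\times[t_0,t_0+1]$. ∎

Since $E[I_je^{2j-2Z_j}]\to0$, Lemma 3 implies that $\int\phi\,e^{2j-2Z_j}dx\to0$ in probability. With (3), this gives, for every $\beta$,
$$\int\phi\,(Z_j+\beta)e^{2j-2Z_j}dx\to\hat\mu(\phi)\quad\text{in probability as }j\to\infty.\tag{6}$$

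For $\Phi:\mathbb R\to[0,\infty)$ put
$$\kappa_k(\Phi)=\sqrt{2/\pi}\;k^{-3/2}\int_0^\infty\Phi(z)\,z\,e^{-z^2/2k}\,dz .$$

**Proposition 4.** *Let $k\to\infty$ along a sequence. Let $\Phi_k$ be measurable with $0\le\Phi_k(z)\le C_0(z_++\sqrt k)$, and let $c_k=o(\sqrt k)$. Put*
$$w(x)=\Phi_k(Z_k(x)+c_k)\,e^{2k-2Z_k(x)}.$$

*(i) $\int\phi\,w\,dx-\kappa_k(\Phi_k)\hat\mu(\phi)\to0$ in probability.*

*(ii) For each $\beta$, the variables $\int\phi\,wI_k\,dx$ are uniformly integrable.*

*Proof.* Shifting $\Phi_k$ by $c_k$ preserves the bound, with a larger $C_0$, and changes $\kappa_k$ by $o(1)$. So we may assume $c_k=0$.

Take $j\ge t_0$ and $k\ge2j$, and set $J_s(x)=1\{Z_t(x)\ge t^{1/10}\text{ for }s\le t\le k\}$. A bar over a variable attached to $x$ denotes its conditional expectation given $\mathcal F_{x,j}$.

*Step 1: truncation.* Apply (5) with $s=t_0$, the bound $\Phi_k(R-\beta)/R\le C_0(1+\sqrt k/R)$, and the Cauchy–Schwarz inequality. Since $R$ is stochastically increasing in its starting point,
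$$E[wI_k(1-J_j)]\le C_\beta\,\mathbf P_0\big(R_{t-t_0}<\beta+t^{1/10}\text{ for some }t\ge j\big)^{1/2}.\tag{7}$$
By the Dvoretzky–Erdős test, this tends to $0$ as $j\to\infty$, uniformly in $k$ and $x\in K$.

*Step 2: second moment.* For $j\le s\le k$ let $V_s(z)=E[wJ_s\mid Z_s=z]$. Then
$$V_s(z)\le Cz\sqrt s\,e^{2s-2z}\,1\{z\ge s^{1/10}\}.$$
For $s\le k/2$ this follows from (5) with $\beta=0$. For $s>k/2$, drop the barrier after time $s$ and use $\sqrt k\le\sqrt{2s}$. Consequently
$$\sup V_s\le Cs\,e^{2s-2s^{1/10}},\qquad EV_s(Z_s)\le Cs .$$

Let $u=wJ_j$. If $|x-y|>3e^{-j}$, then $u(y)-\bar u(y)$ is $\mathcal F_{x,j}$-measurable, hence orthogonal to $u(x)-\bar u(x)$.

Otherwise put $s=k\wedge\log(3/|x-y|)\ge j$. If $s<k$, the closed discs of radius $e^{-s}$ about $x$ and $y$ are disjoint. Using $J_j\le J_s$ and conditioning outside each disc in turn gives
$$E[u(x)u(y)]\le E\big[V_s(Z_s(x))V_s(Z_s(y))\big]\le Cs^2e^{2s-2s^{1/10}}.$$
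For $s=k$ this bound is immediate. The same bound with $s=j$ holds for $E[\bar u(x)\bar u(y)]$. Integrating over $x$ and $y$,
$$E\Big(\int\phi\,(u-\bar u)\,dx\Big)^2\le C\int_j^\infty s^2e^{-2s^{1/10}}ds+C\sup_{s\ge j}s^2e^{-2s^{1/10}}.\tag{8}$$
The right side tends to $0$ as $j\to\infty$.

For fixed $j$, $\bar u$ is bounded, so $\int\phi\,u\,dx$ is bounded in $L^2$. Since $wI_k\le u+wI_k(1-J_j)$, the bound (7) proves (ii).

*Step 3: the conditional mean.* We have $I_kJ_j=I_jJ_j$, and $I_j$ is $\mathcal F_{x,j}$-measurable. Hence on $\Omega_\beta$,
$$w-\overline{wI_k}=wI_k(1-J_j)+(u-\bar u)-\overline{wI_k(1-J_j)} .$$
By (7) and (8), the integral of the right side against $\phi$ is small in $L^1$ for large $j$, uniformly in $k$.

Let $p_t$ be the centered Gaussian density of variance $t$. By (5), on $\Omega_\beta$ and with $y=Z_j(x)+\beta$,
$$\overline{wI_k}=y\,e^{2j-2Z_j}\int_0^\infty\Phi_k(z-\beta)\,\frac{p_{k-j}(z-y)-p_{k-j}(z+y)}{y}\,dz .$$
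Fix $j$ and rescale $z-\beta$ by $\sqrt k$. Dominated convergence shows that the last integral is $\kappa_k(\Phi_k)+o(1)$, uniformly for bounded $y>0$.

The function $Z_j$ is bounded on $K$, and the numbers $\kappa_k(\Phi_k)$ are bounded. Let $k\to\infty$, then $j\to\infty$ using (6), and finally $\beta\to\infty$ using Lemma 3. This proves (i). ∎

## 4. Thinning

**Lemma 5.** *Fix $p$ and $\theta>0$. Let $y_1,\dots,y_p$ and the starting point of $X$ depend on $\varepsilon$, with the starting point at distance at least $1/L$ from every $y_l$. Put $S_l=\pi\mathcal T_\varepsilon(y_l)/(AL)$.*

*(i) If the $y_l$ are at mutual distances at least $\theta$, the $S_l$ converge jointly to independent standard exponential variables.*

*(ii) If $d(y_1,y_2)=\varepsilon^{\alpha+o(1)}$ with $0\le\alpha<1$, then $S_1\wedge S_2$ converges to an exponential variable of rate $2/(1+\alpha)$.*

*Proof.* Let $S=\min_lS_l$. Put $\gamma=p$ in case (i). In case (ii) take $p=2$ and $\gamma=2/(1+\alpha)$.

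Let $G$ be the covariance kernel of $h$, so that $G=-\log d+O(1)$, and put $u=\sum_lG(\cdot,y_l)$. Off the poles, $\frac12\Delta u=\pi p/A$. On the boundaries of the $\varepsilon$-balls, $u=(p/\gamma+o(1))L$.

Optional stopping gives $\sup_xE_xS\le1/\gamma+o(1)$. It also gives $E_xS=1/\gamma+o(1)$, uniformly over $x$ at distance at least $1/L$ from the poles. The heat kernel is bounded at times larger than $1$, so for fixed $t>0$ the position at time $tAL/\pi$ is such a point with probability $1-o(1)$. By the Markov property,
$$E(S-t)_+=\gamma^{-1}P(S>t)+o(1).$$

The second moments of $S$ are bounded, by Kac's moment formula. So for every limit law, $\psi(t)=E(S-t)_+$ satisfies $\psi(0)=1/\gamma$ and $\psi'=-\gamma\psi$ almost everywhere. Thus the limit is exponential of rate $\gamma$.

This proves (ii). For (i), apply the result to subsets of the points and use the Markov property at successive times. This gives $P(S_l>t_l\text{ for all }l)\to\exp(-\sum_l t_l)$. ∎

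**Lemma 6.** *Let $(h,\xi)$ be a limit point, let $V_1,\dots,V_q$ be disjoint open sets, and let $a_1,\dots,a_q>b$. Put*
$$N_i=\#\{x\in V_i:\xi(x)>b\},\qquad N=\sum_i\#\{x\in V_i:\xi(x)\ge a_i\}.$$
*Let $\Psi_l(N_1,\dots,N_q)$ be the probability that a sum of independent $\mathrm{Bin}((N_i-1)_+,e^{-2(a_i-b)})$ variables is at least $l$. Set $\Psi_l=1$ if some $N_i$ is infinite. Then*
$$P(N\ge l\mid h)\ge E[\Psi_l(N_1,\dots,N_q)\mid h].$$

*Proof.* Let $V_i^\theta=\{x\in V_i:d(x,M\setminus V_i)>\theta\}$. Let $N_i^\theta(\xi)$ be the largest number of points of $V_i^\theta\cap\{\xi>b\}$ at mutual distances greater than $\theta$. This function is bounded and lower semicontinuous on $\mathcal S$, and it increases to $N_i$ as $\theta\downarrow0$.

Let $E_\theta$ be the set of $\xi$ for which $\bigcup_i\big(\overline{V_i^\theta}\cap\{\xi\ge a_i\}\big)$ contains $l$ points at mutual distances at least $\theta$. It is closed in $\mathcal S$ and contained in $\{N\ge l\}$.

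At time $t_\varepsilon(b)$, select measurably families realizing the numbers $N_i^\theta(\xi_\varepsilon)$. At most one selected point lies within $\theta/2$ of the current position; discard it. We have $t_\varepsilon(a_i)-t_\varepsilon(b)\sim2(a_i-b)AL/\pi$. By Lemma 5(i), given the past, the remaining points in $V_i$ satisfy $\xi_\varepsilon\ge a_i$ asymptotically independently, each with probability $e^{-2(a_i-b)}$.

Up to $o_P(1)$, the field $h_\varepsilon$ is determined at time $t_\varepsilon(b)$. So for bounded Lipschitz $Y\ge0$ on $H^{-3}$,
$$E[Y(h_\varepsilon);\,\xi_\varepsilon\in E_\theta]\ge E\big[Y(h_\varepsilon)\Psi_l(N_1^\theta(\xi_\varepsilon),\dots,N_q^\theta(\xi_\varepsilon))\big]-o(1).$$
By the portmanteau theorem, this inequality passes to the limit point. Now let $\theta\downarrow0$. ∎

## 5. Comparison with a planar experiment

### 5.1 The experiment

For a large integer $n$ put
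$$\delta=n^{-8},\qquad\lambda=\log(1/\delta),\qquad Q=[-\delta^2/2,\delta^2/2]^2 .$$
Take independent planar Brownian paths, each started uniformly on $\{|z|=\delta\}$ and stopped on $\{|z|=1\}$. Let $\mathcal K_{n,\varepsilon}$ be the least $N$ such that every point of $Q$ is at distance less than $\varepsilon$ from one of the first $N$ paths. Put
$$\zeta_{n,\varepsilon}=\sqrt{2\lambda\mathcal K_{n,\varepsilon}}-m_\varepsilon .$$

Start with any sequence $\varepsilon\to0$. By a diagonal argument, it has a subsequence $\mathcal E$ along which, for every $n$, the variable $\zeta_{n,e^n\varepsilon}$ converges in law in $[-\infty,\infty]$ to some $\zeta_n^0$. We fix $\mathcal E$ until the end of Section 6. It does not depend on $M$.

Let $\zeta_n=\zeta_n^0-W$, where $W$ is an independent centered Gaussian of variance $\lambda/2$. Then $\zeta_n$ has no atoms in $\mathbb R$. Define
$$F_n(z)=P(\zeta_n>z),\qquad\Phi_n(z)=\delta^{-4}e^{2z}F_n(z).$$

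**Lemma 7.** *$\Phi_n$ is nondecreasing.*

*Proof.* If $\zeta_{n,\varepsilon}>z$, some $y\in Q$ is at distance at least $\varepsilon$ from the first $\lfloor(m_\varepsilon+z)^2/2\lambda\rfloor$ paths.

The Green function of the unit disc with pole $y$ has mean $\lambda$ on the circle of radius $\delta$, and equals $L+O(1)$ on $\partial B(y,\varepsilon)$. So each further path hits $B(y,\varepsilon)$ with probability $(\lambda+o(1))/L$. Raising $z$ by $b>0$ adds $(2b+o(1))L/\lambda$ paths. Therefore
$$P(\zeta_{n,\varepsilon}>z+b)\ge(e^{-2b}-o(1))\,P(\zeta_{n,\varepsilon}>z).$$
Pass to the limit at continuity points and convolve with the law of $W$. ∎

### 5.2 Decoupling

**Proposition 8.** *There is an absolute $n_0$ such that the following holds for $n\ge n_0$. Fix a chart, $a\in\mathbb R$ and $r=e^{-k}$. Let $(h,\xi)$ be a limit point along the sequence $e^{n-k}\mathcal E$. Let $B_i=\overline B(x_i,r)$ be finitely many disjoint discs in $D$, with union $B$, and let $Q_i=x_i+rQ$.*

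*On an extension of the probability space there are independent copies $\zeta^i$ of $\zeta_n$, jointly independent of $\mathcal F_B$, with the following properties for each $i$.*

*(U) If $\sigma\le0$ on $D$, then*
$$P\Big(\sup_{Q_i^\circ}\hat\xi>a,\ \ \zeta^i<Z_k(x_i)+a-\tfrac1n\Big)\le e^{-n^3}.$$

*(L) If $\sigma\ge0$ on $D$ and $x_0\notin D$, then*
$$P\Big(\sup_{Q_i}\hat\xi<a,\ \ \zeta^i>Z_k(x_i)+a+\tfrac1n\Big)\le e^{-n^3}.$$

*Proof.* The numbers $n$ and $k$ stay fixed while $\varepsilon\to0$. Write $m=m_\varepsilon$ and $B_i'=\overline B(x_i,\delta r)$.

Wait until $X$ is first outside the interior of $B$. After that time, an *excursion* is a piece of path from a hit of some $B_i'$ to the next hit of $\partial B_i$. Let $\mathcal G$ be generated by the sequence of complementary pieces of path, including the initial one, each parametrized from time zero. By the strong Markov property, the excursions are independent given $\mathcal G$. Up to a time change, each is a planar Brownian path with given starting and exit points.

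Define a clock that does not run during excursions:
$$\ell(t)=\pi\int_0^t\chi(X_s)\,ds,\qquad\tau=\inf\{t:\ell(t)=(m+a)^2/2\}.$$
By Section 2, $\tau/t_\varepsilon(0)\to1$ and $\ell(\tau)=\pi\tau/A+m\langle h_\varepsilon,\chi\rangle+o_P(m)$. Thus
$$a_\varepsilon:=\sqrt{2\pi\tau/A}-m=a-\langle h_\varepsilon,\chi\rangle+o_P(1).\tag{9}$$

No excursion is in progress at time $\tau$. The number $N^i$ of excursions in $B_i$ before $\tau$ is $\mathcal G$-measurable. For $f$ smooth and supported off $B$, so is
$$\frac\pi m\int_0^\tau\Big(f-\chi\int f\,dv\Big)(X_t)\,dt,\tag{10}$$
and the limit of this variable is $\langle\hat h,f\rangle$.

*Step 1: the excursion counts.* Let $\nu_i$ be the uniform probability on $\partial B_i$, and let $U_i$ solve $-\Delta U_i=2\pi(\nu_i-\chi v)$. Let $\varrho_i(z)=\log_+(r/|z-x_i|)$, extended by zero to $M$.

The function $U_i$ is Lipschitz, and harmonic inside $B_i$. The function $U_i+\varrho_i$ is smooth off $x_i$, where it satisfies $\frac12\Delta(U_i+\varrho_i)=\pi\chi$.

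Let $\iota_i(t)$ be the indicator that the initial wait is over and no excursion in $B_i$ is in progress. Apply Itô's formula to $U_i$ during the excursions in $B_i$, and to $U_i+\varrho_i$ between them. Between two such excursions $\varrho_i$ goes from $0$ to $\lambda$. Summing gives
$$\lambda N^i=\ell(\tau)+\int_0^\tau\nabla U_i\cdot dX+\int_0^\tau\iota_i\nabla\varrho_i\cdot dX+O_P(1).\tag{11}$$

For the two-sided stationary motion, time reversal shows that
$$P(\iota_i(t)=1\mid X_t=z)=1-\varrho_i(z)/\lambda\qquad(z\in B_i\setminus B_i').$$
The ergodic theorem therefore gives the limits of all the brackets. These limits hold from any starting point, since $X_1$ has a density and the definition of $\iota_i$ agrees with the stationary one after a finite time.

By the martingale central limit theorem, the two integrals in (11), divided by $m$, converge jointly with $h_\varepsilon$, and the limit is Gaussian. The first limit has the same variance, and the same covariances with $h$, as $\hat h_r(x_i)$. Hence it equals $\hat h_r(x_i)$. The second limit, $W_i$, has variance
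$$\frac1{2\pi}\int_{B_i\setminus B_i'}(1-\varrho_i/\lambda)|\nabla\varrho_i|^2=\frac\lambda2 .$$

The $W_i$ are independent, because the discs are disjoint. If $U$ is harmonic in $B_i$, its flux through each circle about $x_i$ vanishes, so
$$\int_{B_i\setminus B_i'}(1-\varrho_i/\lambda)\,\nabla\varrho_i\cdot\nabla U=0 .$$
This applies to the potential of the integrand in (10). Hence $(W_i)_i$ is independent of $\mathcal F_B$.

Since $m-m_{\varepsilon/r}\to2k$, equation (11) yields the joint convergence
$$Y^i_\varepsilon:=\sqrt{2\lambda N^i}-m_{\varepsilon/r}\Longrightarrow a+Z_k(x_i)+W_i.\tag{12}$$

*Step 2: the endpoints.* Fix $i$ and rescale $B_i$ to the unit disc. Let $y_j$ and $y_j'$ be the initial and final angles of the $j$-th excursion in $B_i$. Densities of angles are taken with respect to the uniform probability.

Given $y_j$, the angle $y_j'$ has density $\mathsf p(\,\cdot-y_j)$, where
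$$\mathsf p(\theta)=\sum_{l\in\mathbb Z}\delta^{|l|}e^{\mathrm il\theta}\ge\tfrac12 .$$
So $(y_j)$ is a Markov chain whose kernel $\Pi$ satisfies Doeblin's condition with constant $\frac12$.

The uniform law is invariant for $\Pi$. To see this, let $u$ be the harmonic extension to $M\setminus B_i'$ of a smooth function $f$ on $\partial B_i'$. The mean of $\Pi f$ is the mean of $u$ on $\partial B_i$. Since $M$ is closed, $u$ has zero flux through every intermediate circle. So this mean equals the mean of $f$.

Let $c(y,y')$ be bounded with $\iint c(y,y')\mathsf p(y'-y)\,dy\,dy'=0$. Let $e_j$ be independent standard exponentials, independent of the angles. We claim that for $q\ge2$ and every integer $N_*\ge1$,
$$\Big\|\max_{N\le N_*}\Big|\sum_{j\le N}e_j\,c(y_j,y_j')\Big|\Big\|_q\le Cq^2\|c\|_\infty\sqrt{N_*},\tag{13}$$
where $C$ is absolute.

Indeed, put $\bar c(y)=\int c(y,y')\mathsf p(y'-y)\,dy'$ and $\gamma=\sum_{j\ge0}\Pi^j\bar c$. Then $\|\gamma\|_\infty\le4\|c\|_\infty$. The variables
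$$e_jc(y_j,y_j')+\gamma(y_{j+1})-\gamma(y_j)$$
are martingale differences with $L^q$ norm at most $Cq\|c\|_\infty$. Burkholder's inequality, whose constant is $O(q)$, gives (13).

*Step 3: the inner part of an excursion.* Consider a path from $\{|z|=\delta\}$ to $\{|z|=1\}$. If it misses $\{|z|\le\delta^2\}$, define its *core* to be a cemetery point $\dagger$. Otherwise the core is the triple $(\theta,\Gamma,\theta')$, where:

- $\theta$ is the angle at which the path first hits $\{|z|\le\delta^2\}$;
- $\Gamma$ is its trace in $\{|z|\le\delta^2\}$;
- $\theta'$ is the angle at which it first hits $\{|z|=\delta\}$ after its last visit to $\{|z|\le\delta^2\}$.

Let $\mathbf Q$ be the law of the core of a path in the planar experiment.

Brownian motion started on $\{|z|=\delta\}$ leaves the annulus $\{\delta^2<|z|<1\}$ through each boundary circle with probability $\frac12$. Given either outcome, its angular displacement has density
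$$\alpha(\theta)=\sum_{l\in\mathbb Z}\frac{e^{\mathrm il\theta}}{\cosh(l\lambda)} .$$
Apply the strong Markov property at the successive crossings between the radii $\delta^2$ and $\delta$, and sum over their number. This shows that the core of an excursion from $y$ to $y'$ has the following density with respect to $\mathbf Q$:
$$\psi_{y,y'}(\theta,\Gamma,\theta')=\frac{\alpha(\theta-y)\,\alpha(y'-\theta')}{\mathsf p(y'-y)},\qquad\psi_{y,y'}(\dagger)=\frac{\alpha(y'-y)}{\mathsf p(y'-y)} .$$

The Fourier coefficients of $\psi_{y,y'}-1$ in $(\theta,\theta')$ are
$$c_{l,l'}(y,y')=\frac{e^{-\mathrm ily-\mathrm il'y'}}{\cosh(l\lambda)\cosh(l'\lambda)\,\mathsf p(y'-y)}-1_{\{l=l'=0\}} .$$
They are centered in the sense of Step 2, and $\|c_{l,l'}\|_\infty\le C\delta^{\max(1,|l|+|l'|)}$. The function $\psi_{y,y'}(\dagger)-1$ is also centered, and is $O(\delta)$.

Put
$$\mathsf G_N=\sum_{j\le N}e_j\psi_{y_j,y_j'},\qquad S_N=\sum_{j\le N}e_j,\qquad N_*=\lceil m^2/\lambda\rceil .$$
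Sum (13) over all these coefficients, take $q=n^3$, and apply Markov's inequality. Since $q^2\delta=n^{-2}$, there is an absolute $C_1$ such that, with probability at least $1-e^{-n^3}$,
$$\max_{N\le N_*}\|\mathsf G_N-S_N\|_\infty\le\Delta_*:=C_1n^{-2}\sqrt{N_*}.\tag{14}$$

*Step 4: the coupling.* We use the soft local time construction [PT, Section 4], in the following form. Take a Poisson process of pairs (core, height) with intensity $\mathbf Q\otimes dt$, $t>0$, and probability densities $\psi_1,\psi_2,\dots$ with respect to $\mathbf Q$. Define $e_N$ recursively as the least value for which the graph of $\sum_{j\le N}e_j\psi_j$ reaches a new point. Then the $e_j$ are independent standard exponentials, and the cores reached are independent with densities $\psi_j$.

Take one such Poisson process for each $i$, independent of each other and of $\mathcal G$. Given $\mathcal G$, use it with $\psi_j=\psi_{y_j,y_j'}$ to generate the cores of the excursions in $B_i$. The resulting $e_j$ are independent of $\mathcal G$, so (14) applies. The first $N$ true cores are exactly the points on or below the graph of $\mathsf G_N$.

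Listed by increasing height, the Poisson points give an i.i.d. sequence of *reference cores* with law $\mathbf Q$. Let $\mathcal K^i$ be the covering number of Section 5.1 for this sequence, at radius $\varepsilon/r$. For small $\varepsilon$, this number depends only on the cores. The variables
$$\zeta_\varepsilon^i=\sqrt{2\lambda\mathcal K^i}-m_{\varepsilon/r}$$
are independent copies of $\zeta_{n,\varepsilon/r}$, jointly independent of $\mathcal G$.

With probability $1-o(1)$ we have $N^i\le N_*$ and $S_{N_*}\le2N_*$, and every interval of length $2\Delta_*$ in $[0,3N_*]$ contains at most $3\Delta_*$ heights. The last statement follows from Chernoff's bound, since $\Delta_*\asymp\sqrt{N_*}\to\infty$.

Suppose these events and (14) hold. Then the first $N^i$ true cores include the first $N^i-3\Delta_*$ reference cores, and are included in the first $N^i+3\Delta_*$. Changing $N^i$ by $3\Delta_*$ changes $\sqrt{2\lambda N^i}$ by $3C_1n^{-2}\sqrt\lambda+o_P(1)$. We choose $n_0$ so that $3C_1n^{-2}\sqrt\lambda<1/(2n)$ for $n\ge n_0$.

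If $\sigma\le0$, the Riemannian $\varepsilon$-ball about a point of $Q_i$ contains the Euclidean one. If such a ball is unvisited at time $\tau$, the first inclusion above gives $\mathcal K^i>N^i-3\Delta_*$. Thus
$$P\Big(\sup_{Q_i^\circ}\xi_\varepsilon>a_\varepsilon,\ \ \zeta_\varepsilon^i<Y_\varepsilon^i-\tfrac1n\Big)\le e^{-n^3}+o(1).$$

If $\sigma\ge0$, the inclusion of balls is reversed. If also $x_0\notin D$, all visits to $B_i'$ occur during excursions. If all the balls are visited by time $\tau$, the second inclusion gives $\mathcal K^i\le N^i+3\Delta_*$. Thus
$$P\Big(\sup_{Q_i}\xi_\varepsilon<a_\varepsilon,\ \ \zeta_\varepsilon^i>Y_\varepsilon^i+\tfrac1n\Big)\le e^{-n^3}+o(1).$$

*Step 5: the limit.* Pass to a further subsequence along which all these variables converge jointly. Since $\varepsilon/r\in e^n\mathcal E$, the limits $\zeta^{0,i}$ of the $\zeta^i_\varepsilon$ are independent copies of $\zeta_n^0$.

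They are independent of the limits of the $\mathcal G$-measurable variables (10) and (12). Those limits generate $\mathcal F_B\vee\sigma((W_i)_i)$. By Step 1, the variables $\zeta^i=\zeta^{0,i}-W_i$ are therefore independent copies of $\zeta_n$, jointly independent of $\mathcal F_B$.

The two events displayed at the end of Step 4 are open conditions on $(\xi_\varepsilon,a_\varepsilon,\zeta^i_\varepsilon,Y_\varepsilon^i)$. The portmanteau theorem, (9) and (12) now give (U) and (L). ∎

## 6. Proof of Theorem 1

### 6.1 A lower bound on the number of late points

**Lemma 9.** *Take a chart with $\sigma\ge0$ and $x_0\notin D$, an open set $V\subset D$, and $\phi\in C_c(V)$ with $0\le\phi\le1$. Let $b=20\log n+O(1)$ and $k=k_n\in[n,4n^2]$. For each $n$, let $(h,\xi)$ be any limit point along $e^{n-k}\mathcal E$. Then for every $\eta\in(0,1)$, as $n\to\infty$,*
$$E\Big((1-\eta)e^{-2/n}\!\int\phi\,\Phi_n\big(Z_k-b+\tfrac1n\big)e^{2k-2Z_k}dx-e^{-2b}\#\{x\in V:\hat\xi(x)\ge-b\}\Big)_+\to0 .$$

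*Proof.* Let $r=e^{-k}$ and $s=\delta^2r$. For $y\in[0,s)^2$, consider the points $x$ of $y+s\mathbb Z^2$ that lie in the support of $\phi$. There are at most $Cs^{-2}$ of them. For large $n$, their discs of radius $r$ lie in $V$. Put
$$\Lambda_y=\sum_x\phi(x)F_n\big(Z_k(x)-b+\tfrac1n\big),\qquad N_y=\#\Big\{x:\sup_{x+rQ}\hat\xi\ge-b\Big\}.$$

Split these points into $9\delta^{-4}=9n^{32}$ sublattices of spacing $3r$. Apply Proposition 8 to each sublattice, with $a=-b$.

On one sublattice, let $\Lambda$ be its contribution to $\Lambda_y$, and let
$$S=\sum_i\phi(x_i)\,1\{\zeta^i>Z_k(x_i)-b+\tfrac1n\}.$$
Given $\mathcal F_B$, the variable $S$ has mean $\Lambda$ and variance at most $\Lambda$. The inequality $(t-c)_+\le t^2/4c$, with $t=\Lambda-S$ and $c=\eta\Lambda$, gives $E((1-\eta)\Lambda-S)_+\le1/(4\eta)$. Using (L) and summing over the sublattices,
$$E\big((1-\eta)\Lambda_y-N_y\big)_+\le\frac{9n^{32}}{4\eta}+Cs^{-2}e^{-n^3}=o(e^{2b}),$$
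uniformly in $y$.

For almost every $y$ we have $N_y\le\#\{x\in V:\hat\xi(x)\ge-b\}$. Indeed, the suprema over the closed squares are attained, and a given finite set meets the boundaries of the squares only for a null set of $y$.

The average of $\Lambda_y$ over $y$ is
$$s^{-2}\int\phi\,F_n\big(Z_k-b+\tfrac1n\big)dx=e^{2b-2/n}\int\phi\,\Phi_n\big(Z_k-b+\tfrac1n\big)e^{2k-2Z_k}dx .$$
Jensen's inequality completes the proof. ∎

### 6.2 Tightness bounds the planar tail

**Lemma 10.** *There is $C_0$ such that $\Phi_n(z)\le C_0z$ whenever $n\ge n_0$ and $\sqrt n\le z\le2n$.*

*Proof.* Suppose not. Then $\Phi_n(z_n)/z_n\to\infty$ along some sequence $n\to\infty$, with $z_n\in[\sqrt n,2n]$. Put $k=z_n^2$ and $b=20\log n$.

Take $M$ to be the unit sphere. For each $n$, take a limit point $(h,\xi^{(n)})$ along $e^{n-k}\mathcal E$. By (1), there is an $a$ such that $P(\max\xi^{(n)}\ge a)\le\frac12$ for all $n$.

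Fix a chart and a nonzero $\phi$ as in Lemma 9. For each fixed $H>0$, Lemma 7 gives $\Phi_n\ge H\sqrt k\,1_{[\sqrt k,\infty)}$ for all large $n$. This minorant satisfies the hypothesis of Proposition 4, and its $\kappa_k$ equals $H\sqrt{2/(\pi e)}$. Since $\hat\mu(\phi)>0$ almost surely and $H$ is arbitrary, Proposition 4 and Lemma 9 give
$$e^{-2b}\,\#\{\hat\xi^{(n)}\ge-b\}\to\infty\quad\text{in probability}.$$

Choose $c$ with $P(h_\chi<c)\ge\frac34$. On that event, every point just counted has $\xi^{(n)}>-b-c$. Apply Lemma 6 with $V_1=M$, $l=1$ and lower level $-b-c$. It gives $\liminf P(\max\xi^{(n)}\ge a)\ge\frac34$, a contradiction. ∎

Put $\tilde\Phi_n=\Phi_n1_{(-\infty,2n]}$. By Lemmas 7 and 10,
$$\tilde\Phi_n(z)\le C_0(z_++\sqrt n)\qquad(z\in\mathbb R).$$
In particular the numbers $\kappa_n(\tilde\Phi_n)$ are bounded. From now on $n\to\infty$ along a fixed subsequence on which
$$\kappa_n(\tilde\Phi_n)\to\kappa\in[0,\infty).$$
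This $\kappa$ is defined from the planar experiment alone, so it is the same for all surfaces.

Now let $M$ and $x_0$ be arbitrary, and let $(h,\xi)$ be a limit point along $\mathcal E$. We apply the preceding results with $k=n$.

### 6.3 Two matching bounds

Call a geodesic ball *regular* if its boundary is almost surely $\mu$-null. For each centre, all but countably many radii give regular balls, because $E[\mu(\cdot)/\mu(M)]$ is a finite measure.

**Proposition 11.** *Let $b_n=20\log n$. For every open $V\subset M$,*
$$\big(\kappa\mu(V)-e^{-2b_n}\#\{x\in V:\xi(x)>-b_n\}\big)_+\to0\quad\text{in probability}.$$

*Proof.* Fix $\eta>0$. Suppose first that $V$ lies in a chart with $0\le\sigma\le\eta$ and $x_0\notin D$, and let $\phi$ be as in Lemma 9. Since $\Phi_n\ge\tilde\Phi_n$, that lemma and Proposition 4(i) give, for each fixed $c$,
$$e^{-2b_n}\#\{x\in V:\hat\xi(x)\ge-b_n+c\}\ge\kappa e^{-2c}\hat\mu(\phi)-o_P(1).$$
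On the event $c-\eta\le h_\chi<c$, the points counted have $\xi>-b_n$, and $e^{-2c}\hat\mu(\phi)\ge e^{-6\eta}\mu(\phi)$. Let $c$ range over $\eta\mathbb Z$, and let $\phi\uparrow1_V$. This proves the claim with $e^{-6\eta}\kappa$ in place of $\kappa$.

For general $V$, cover $M\setminus\{x_0\}$ by countably many regular balls $O_i$, each inside such a chart. The open sets $(V\cap O_i)\setminus\bigcup_{j<i}\overline{O_j}$ are disjoint and carry all of $\mu(V)$. Add the bounds for finitely many of them, let their number grow, and then let $\eta\to0$. ∎

**Proposition 12.** *Almost surely, for all $a\in\mathbb R$ and all Borel $V\subset M$,*
$$E\big[\#\{x\in V:\xi(x)\ge a\}\,\big|\,h\big]\le\kappa e^{-2a}\mu(V).$$

*Proof.* Take a chart with $-\eta\le\sigma\le0$, a nonnegative $\phi\in C_c(D)$ and $a\in\mathbb R$. Put $\Sigma=\sum_{x:\hat\xi(x)>a}\phi(x)$. We will show that
$$E[\Sigma\mid h]\le\kappa e^{-2a}\hat\mu(\phi).\tag{15}$$

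This suffices. Using a regular conditional law and monotonicity, (15) holds simultaneously for all $a$, so we may replace $a$ by $a+h_\chi$. This bounds the conditional mean of $\sum_{\xi(x)>a}\phi(x)$ by $e^{4\eta}\kappa e^{-2a}\mu(\phi)$. Now use a partition of unity, let $\eta\to0$, and use continuity of the bound in $a$.

To prove (15), let $Y$ be a Lipschitz function, with values in $[0,1]$, of finitely many variables $\langle\hat h,f_l\rangle$ with $f_l$ smooth. Put $r=e^{-n}$ and $s=\delta^2r$.

Fix a smooth, compactly supported $\vartheta$ equal to $1$ on $B(0,2)$. Define $Y^x$ by replacing each $f_l$ by $f_l\,(1-\vartheta((\cdot-x)/r))$. Then $Y^x$ is $\mathcal F_{x,n}$-measurable. The removed functions have $H^{1/2}$ norm $O(\sqrt r)$, by interpolation between $L^2$ and $H^1$. Also $\hat h\in H^{-1/2}$ almost surely. Hence
$$\sup_{x\in\operatorname{supp}\phi}|Y^x-Y|\to0\quad\text{almost surely}.\tag{16}$$

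Let $E_x$ be the event that $\hat\xi>a$ somewhere in $x+rQ^\circ$. Each point where $\hat\xi>a$ makes $E_x$ occur for all $x$ in a square of area $s^2$ about that point. So, with the notation of Section 3, Fatou's lemma gives
$$E[Y\Sigma;\Omega_\beta]\le\liminf_n\,s^{-2}\!\int\phi(x)\,E[Y^xI_n(x);E_x]\,dx .\tag{17}$$

The variable $Y^xI_n(x)$ is $\mathcal F_{x,n}$-measurable. Applying (U) to the single disc $\overline B(x,r)$,
$$E[Y^xI_n(x);E_x]\le E\big[Y^xI_n(x)F_n\big(Z_n(x)+a-\tfrac1n\big)\big]+e^{-n^3}.$$
Moreover $F_n(z)\le\delta^4e^{-2z}\tilde\Phi_n(z)+F_n(2n)$. By Lemma 10,
$$s^{-2}\big(F_n(2n)+e^{-n^3}\big)\le2C_0ne^{-2n}+n^{32}e^{2n-n^3}\to0 .$$

Define
$$\Xi_n=\int\phi\,I_n\,\tilde\Phi_n\big(Z_n+a-\tfrac1n\big)e^{2n-2Z_n}dx .$$
By Proposition 4, these $h$-measurable variables are uniformly integrable, and $(\Xi_n-\kappa\hat\mu(\phi))_+\to0$ in probability. So a subsequence converges weakly in $L^1$ to an $h$-measurable limit $\Xi\le\kappa\hat\mu(\phi)$.

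By (16) and uniform integrability, we may replace $Y^x$ by $Y$ in the resulting bound on (17). We obtain
$$E[Y\Sigma;\Omega_\beta]\le e^{-2a}E[Y\,\Xi].$$
Both sides are integrals of $Y$ against finite measures. By a monotone class argument, the inequality extends to all $h$-measurable $Y\ge0$. Thus (15) holds on $\Omega_\beta$. Lemma 3 completes the proof. ∎

### 6.4 Identification of the limit

Let $V_1,\dots,V_q$ be disjoint open sets and let $a_1,\dots,a_q\in\mathbb R$. Let $N$ be as in Lemma 6, and put
$$\Lambda=\kappa\sum_ie^{-2a_i}\mu(V_i).$$

Apply Lemma 6 with $b=-b_n$. By Proposition 11 and the Poisson approximation of the binomial law,
$$P(N\ge l\mid h)\ge\sum_{j\ge l}e^{-\Lambda}\frac{\Lambda^j}{j!}\qquad\text{for all }l\ge1 .$$
The right sides sum over $l$ to $\Lambda$. By Proposition 12, the left sides sum to at most $\Lambda$. So equality holds for every $l$. Taking $l=1$ and using continuity in the $a_i$,
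$$P\Big(\sup_{V_i}\xi\le a_i\text{ for all }i\,\Big|\,h\Big)=\exp\Big(-\kappa\sum_ie^{-2a_i}\mu(V_i)\Big).\tag{18}$$

Take a countable base of regular balls. By Proposition 12, almost surely $\xi=-\infty$ on all their boundaries. Finitely many such balls cut $M$, apart from these boundaries, into disjoint open sets. So (18) determines the joint conditional law of the suprema over the balls, and these suprema generate the Borel $\sigma$-field of $\mathcal S$.

The Poisson field of Theorem 1 also satisfies (18). We have therefore proved the convergence in Theorem 1 along $\mathcal E$, for every surface and every starting point, with one constant $\kappa=\kappa(\mathcal E)\in[0,\infty)$.

If $\kappa(\mathcal E)=0$, then $\max\xi_\varepsilon\to-\infty$ in probability along $\mathcal E$ on the sphere, contrary to (1). So $\kappa(\mathcal E)>0$. Since $\mathcal E$ was extracted from an arbitrary sequence, this already gives tightness on every surface.

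Finally, take $M=\mathbb T^2$. Comparing with (2),
$$E\exp\big(-\kappa(\mathcal E)\,\mu(\mathbb T^2)e^{-2a}\big)=E\exp(-X_\star e^{-2a})\qquad(a\in\mathbb R).$$
The left side is strictly decreasing in $\kappa(\mathcal E)$, and the right side does not depend on $\mathcal E$. Hence $\kappa$ is the same for every $\mathcal E$. This proves Theorem 1. By uniqueness of Laplace transforms, it also shows that $X_\star$ has the law of $\kappa\mu(\mathbb T^2)$. ∎

## 7. Proof of Corollary 2

We have $\frac A\pi L(2L-\log L+z)=t_\varepsilon(z/2+o(1))$.

**(a)** The maximum is continuous on $\mathcal S$. Maximizers converge whenever the limit has a unique maximizer, which holds almost surely for $\xi$. The point $X_{C_\varepsilon}$ lies within distance $\varepsilon$ of a maximizer of $\xi_\varepsilon$. The stated limit is the law of the highest atom of the Poisson process.

**(b)** Suppose $\xi_\varepsilon\to\xi$ in $\mathcal S$, $a_\varepsilon\to a$, and $\xi$ does not take the value $a$. Then the closures of the sets $\{\xi_\varepsilon>a_\varepsilon\}$ converge to $\{\xi>a\}$. Apply this with $a=z/2$.

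**(c)** Fix $a<z/2$ and put $\mathcal U=\{\xi_\varepsilon>a\}$, which contains $\mathcal U_\varepsilon$ for small $\varepsilon$. Take any sequences $\varepsilon\to0$ and $\theta_\varepsilon\to0$. Let $\mathcal B$ be the event that $\mathcal U$ contains two points at a distance in $[\varepsilon^{1-\eta},\theta_\varepsilon]$. It suffices to show that $P(\mathcal B)\to0$. Enlarging $\theta_\varepsilon$ enlarges $\mathcal B$, so we may let $\theta_\varepsilon\to0$ as slowly as we wish.

Join two points of $\mathcal U$ if their distance is at most $\theta_\varepsilon$, and call the resulting components *clusters*. Let $N_\varepsilon$ be their number. Let $N_\varepsilon'$ be the number that *survive*, meaning that they meet $\{\xi_\varepsilon>a+1\}$.

By Theorem 1 and the argument for (b), if $\theta_\varepsilon\to0$ slowly enough, then $(N_\varepsilon,N_\varepsilon')\Rightarrow(N,N')$. Here $N$ is finite and, given $N$, the variable $N'$ is $\mathrm{Bin}(N,e^{-2})$. In particular,
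$$E\big[N_\varepsilon'/N_\varepsilon-e^{-2};\,N_\varepsilon\ge1\big]\to0.\tag{19}$$

The set $\{\xi_\varepsilon>a-1\}$ contains $\mathcal U$ and is determined at time $t_\varepsilon(a-1)$. It converges in law to a finite set, so the area of its $1/L$-neighbourhood tends to $0$ in probability. Since the heat kernel is bounded, $X_{t_\varepsilon(a)}$ is at distance at least $1/L$ from $\mathcal U$ with probability $1-o(1)$.

On that event, apply Lemma 5 conditionally on the past at time $t_\varepsilon(a)$. Each cluster survives with probability at least $e^{-2}-o(1)$. On $\mathcal B$, one cluster contains two points at distance at least $\varepsilon^{1-\eta}$. By Lemma 5(ii) and inclusion–exclusion, that cluster survives with probability at least
$$2e^{-2}-e^{-4/(2-\eta)}-o(1)=e^{-2}+c_\eta-o(1),\qquad c_\eta>0 .$$
The left side of (19) is therefore at least $c_\eta E[1/N_\varepsilon;\mathcal B]-o(1)$. Since $N_\varepsilon$ is tight, $P(\mathcal B)\to0$. ∎

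## References

[AS] E. Aïdékon, Z. Shi, *The Seneta–Heyde scaling for the branching random walk*, Ann. Probab. 42 (2014).

[Be] D. Belius, *Gumbel fluctuations for cover times in the discrete torus*, Probab. Theory Related Fields 157 (2013).

[Ber] N. Berestycki, *An elementary approach to Gaussian multiplicative chaos*, Electron. Commun. Probab. 22 (2017).

[BGP] D. de Bernardini, C. Gallesco, S. Popov, *On uniform closeness of local times of Markov chains and i.i.d. sequences*, Stochastic Process. Appl. 128 (2018).

[BK] D. Belius, N. Kistler, *The subleading order of two dimensional cover times*, Probab. Theory Related Fields 167 (2017), 461–552.

[BL] M. Biskup, O. Louidor, *Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field*, Comm. Math. Phys. 375 (2020).

[BRZ] D. Belius, J. Rosen, O. Zeitouni, *Tightness for the cover time of the two dimensional sphere*, Probab. Theory Related Fields 176 (2020), 1357–1437, and its published correction.

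[CGPV] F. Comets, C. Gallesco, S. Popov, M. Vachkovskaia, *On large deviations for the cover time of two-dimensional torus*, Electron. J. Probab. 18 (2013).

[CLS] A. Cortines, O. Louidor, S. Saglietti, *A scaling limit for the cover time of the binary tree*, Adv. Math. 391 (2021).

[DPRZ] A. Dembo, Y. Peres, J. Rosen, O. Zeitouni, *Cover times for Brownian motion and random walks in two dimensions*, Ann. of Math. 160 (2004), 433–464.

[DRSV1] B. Duplantier, R. Rhodes, S. Sheffield, V. Vargas, *Critical Gaussian multiplicative chaos: convergence of the derivative martingale*, Ann. Probab. 42 (2014).

[DRSV2] B. Duplantier, R. Rhodes, S. Sheffield, V. Vargas, *Renormalization of critical Gaussian multiplicative chaos and KPZ relation*, Comm. Math. Phys. 330 (2014); arXiv:1212.0529.

[DRZ] A. Dembo, J. Rosen, O. Zeitouni, *Limit law for Brownian cover time of the two-dimensional torus*, arXiv:2610.03555 (2026).

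[HMP] X. Hu, J. Miller, Y. Peres, *Thick points of the Gaussian free field*, Ann. Probab. 38 (2010).

[LS] O. Louidor, S. Saglietti, *A limit in law for the cover time and last visited vertex of wired planar domains*, arXiv:2602.21277 (2026).

[Po] E. Powell, *Critical Gaussian chaos: convergence and uniqueness in the derivative normalisation*, Electron. J. Probab. 23 (2018); arXiv:1704.06058.

[PT] S. Popov, A. Teixeira, *Soft local times and decoupling of random interlacements*, J. Eur. Math. Soc. 17 (2015).

[Zh] Y. Zhou, *A limit law for the cover time of the two-dimensional discrete torus*, arXiv:2610.01852 (2026).
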